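\documentclass[11pt]{scrartcl}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pf}{\operatorname{Pf}}

\title{Matroid Bases with Congruency Constraints on the Intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lendl, Peis and Timmermans showed that a cheapest pair of bases $X,Y$ of two matroids with $|X\cap Y|=k$ can be found in strongly polynomial time. We add further cardinality constraints on $X$, $Y$ and $X\cap Y$, taken modulo fixed integers. Algebraic algorithms handle such constraints for linear matroids, but their running time is pseudo-polynomial in the costs.

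We remove this dependence. For every fixed finite abelian group, we give a randomized polynomial-time algorithm for group-constrained linear matroid parity over the rationals with arbitrary costs. This solves the problem above for rationally represented matroids. It also yields randomized strongly polynomial algorithms for minimum-cost perfect matchings, $T$-joins and circulations under congruency constraints. In particular, it finds a shortest odd cycle in an undirected graph with arbitrary conservative weights.

All of this follows from one theorem. A cheapest monomial of a multilinear polynomial can be found in randomized polynomial time whenever, for some fixed $w$, its partial derivatives with respect to any $w$ variables are algebraically dependent.
\end{abstract}

\section{Introduction}

Linear optimization over one matroid, over the intersection of two matroids, and over the parity bases of a linear matroid \cite{IK} is possible in polynomial time for arbitrary costs. The algorithms rest on convexity: they certify optimality by dual variables. Most side constraints destroy this structure. Lendl, Peis and Timmermans \cite{LPT} found an exception. One may prescribe the exact size of the intersection of two bases, and a primal-dual algorithm still works. They placed this problem at the boundary of efficient solvability.

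Beyond that boundary, the main general tool is algebraic. One encodes the feasible solutions as monomials of a determinant or Pfaffian and stores their costs in the exponent of an extra variable \cite{MVV,CGM}. This handles many side constraints, but it takes time proportional to the numerical value of the costs. In this paper we show that, for congruency constraints, this restriction can be removed altogether.

\paragraph{The model.}
Let $\mathcal M_1=(E,\mathcal B_1)$ and $\mathcal M_2=(E,\mathcal B_2)$ be matroids with base sets $\mathcal B_1,\mathcal B_2$, represented by rational matrices. Fix a finite abelian group $\Gamma$ of order $s\ge2$. We are given an integer $k$, an element $\gamma\in\Gamma$, costs $c_0,c_1,c_2\colon E\to\qq$, and labels $\ell_0,\ell_1,\ell_2\colon E\to\Gamma$. Costs and labels of sets are sums over their elements. Problem $(P^\Gamma_{=k})$ is
\begin{align*}
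\min\ & c_1(X)+c_2(Y)+c_0(X\cap Y)\\
\text{s.t. } & X\in\mathcal B_1,\quad Y\in\mathcal B_2,\\
& |X\cap Y|=k,\\
& \ell_1(X)+\ell_2(Y)+\ell_0(X\cap Y)=\gamma .
\end{align*}
With $\Gamma=\zz_{q_1}\times\dots\times\zz_{q_p}$, the last line expresses, for instance, the constraints $|X\cap Y\cap R_i|\equiv k_i \pmod{q_i}$ for given sets $R_1,\dots,R_p\subseteq E$. Without the last line and with $c_0=0$, this is problem $(P_{=k})$ of \cite{LPT}.

Our randomized algorithms always stop within the stated time and are correct with probability at least $2/3$. Since feasibility can be checked, repetition makes the error exponentially small.

\paragraph{Related literature on congruency constraints.}
Iwamasa and Takazawa \cite{IT} extended the results of \cite{LPT} to valuated matroids. For a single matroid, a cheapest basis with a given group label can be found in fixed-parameter time \cite{LOX}. For two matroids given by independence oracles, even deciding whether there is a common basis of odd weight needs exponentially many queries \cite{HIMOS}. So some assumption such as linearity is necessary in $(P^\Gamma_{=k})$. For linear matroids, the closest earlier result is the randomized pseudo-polynomial algorithm of Camerini, Galbiati and Maffioli \cite{CGM}.

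The size of the costs is an obstacle already in graphs. For bipartite matchings and for circulations, one parity constraint can be handled with arbitrary costs \cite{AWZ}. For general fixed moduli, N\"agele, Santiago and Zenklusen \cite{NSZ} gave a randomized algorithm for circulations with unary costs. In non-bipartite graphs, even parity has resisted. Geelen and Kapadia \cite{GK} gave a randomized algorithm for smallest $T$-joins under parity constraints. Schlotter and Seb\H{o} \cite{SS} left open the complexity of the minimum-weight odd $T$-join problem, and of the equivalent problem of finding a shortest odd cycle under conservative weights; see also \cite{Sebo}.

\paragraph{Our contribution.}
In Section~\ref{sec:red}, we reduce $(P^\Gamma_{=k})$ to linear matroid parity with a group constraint, and then to finding a cheapest monomial of a multilinear polynomial. This polynomial has a local property that we call \emph{$w$-dependence}, where $w$ depends only on $\Gamma$.

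Section~\ref{sec:alg} contains our main result: for every fixed $w$, a cheapest monomial of a $w$-dependent polynomial can be found in randomized polynomial time, for arbitrary costs. The algorithm only evaluates the polynomial and uses no dual variables.

Section~\ref{sec:rec} applies the result to recoverable robust optimization, and Section~\ref{sec:graphs} to matchings, $T$-joins and circulations. As far as we know, no polynomial algorithm for binary costs, randomized or not, was known for parity-constrained linear matroid intersection, for parity-constrained matching in general graphs, or for bipartite matching with a general fixed modulus.

Our result has three limitations. The algorithm is randomized, it needs a rational representation, and the degree of its running time is $O(s\log^2 s)$. In particular, it does not give a polynomial algorithm for a second \emph{exact} cardinality constraint, which would include minimum-cost exact matching.

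\section{Reduction of $(P^\Gamma_{=k})$ to a cheapest monomial problem}\label{sec:red}

An instance of \emph{linear matroid parity} consists of pairs of vectors $u_e,v_e\in\qq^{2r}$ for $e\in[m]=\{1,\dots,m\}$. A set $S\subseteq[m]$ is a \emph{parity base} if the list $(u_e,v_e)_{e\in S}$ is a basis of $\qq^{2r}$. Given $c\in\qq^m$, $\ell\colon[m]\to\Gamma$ and $\gamma\in\Gamma$, problem $(Q^\Gamma)$ asks for a parity base $S$ with $\ell(S)=\gamma$ that minimizes $c(S)$.

\begin{theorem}\label{t:parity}
Problem $(P^\Gamma_{=k})$ reduces to $(Q^\Gamma)$.
\end{theorem}

\begin{proof}
Let $\mathcal M_1$ and $\mathcal M_2$ have ranks $r_1$ and $r_2$, and let them be represented by vectors $\alpha_e\in\qq^{r_1}$ and $\beta_e\in\qq^{r_2}$. For bases $X,Y$, the equation $|X\cap Y|=k$ is equivalent to $|X\triangle Y|=d$, where $d:=r_1+r_2-2k$. We may assume $d\ge0$. Choose Vandermonde vectors $\zeta_e\in\qq^d$, any $d$ of which are independent.

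In $\qq^{r_1}\oplus\qq^{r_2}\oplus\qq^d$, create three pairs for each $e\in E$:
\begin{itemize}
\item $(\alpha_e,\zeta_e)$ with cost $c_1(e)$ and label $\ell_1(e)$, standing for $e\in X\setminus Y$;
\item $(\beta_e,\zeta_e)$ with cost $c_2(e)$ and label $\ell_2(e)$, standing for $e\in Y\setminus X$;
\item $(\alpha_e,\beta_e)$ with cost $(c_0+c_1+c_2)(e)$ and label $(\ell_0+\ell_1+\ell_2)(e)$, standing for $e\in X\cap Y$.
\end{itemize}
Any two of these pairs share a vector, so a parity base contains at most one of them. A choice of at most one pair per element is a parity base exactly when it gives a basis of each of the three summands. This means $X\in\mathcal B_1$, $Y\in\mathcal B_2$ and $|X\triangle Y|=d$. Costs and labels agree by construction.
\end{proof}

For a multilinear polynomial $g=\sum_{S\subseteq[m]}g_Sx^S$, where $x^S=\prod_{e\in S}x_e$, the \emph{support} is the family of sets $S$ with $g_S\ne0$. We write $\partial_e=\partial/\partial x_e$ and $\partial_U=\prod_{e\in U}\partial_e$.

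\begin{defi}
A multilinear polynomial $g\in\qq[x_1,\dots,x_m]$ is \emph{$w$-dependent} if, for every $W\subseteq[m]$ with $|W|=w$, the $2^w$ polynomials $\partial_Ug$, $U\subseteq W$, are algebraically dependent over $\qq$.
\end{defi}

\begin{theorem}\label{t:poly}
Let $w$ be the smallest positive integer with $2^w>2sw^2$, so that $2^w=O(s\log^2s)$. The feasible sets of an instance of $(Q^\Gamma)$ form the support of a $w$-dependent polynomial $g$. It has integer coefficients of polynomial size and can be evaluated in polynomial time.
\end{theorem}

\begin{proof}
Scale the vectors to be integral and let $A(x)=\sum_e x_e(u_ev_e^\top-v_eu_e^\top)$. We use the standard identity (see \cite{Lov,CGM})
\[
P(x):=\Pf A(x)=\sum_{|S|=r}\det\big((u_e,v_e)_{e\in S}\big)\,x^S .
\]
Let $g$ be the sum of the terms with $\ell(S)=\gamma$. Its support and coefficients are as claimed. To evaluate it, write $\Gamma=\zz_{q_1}\times\dots\times\zz_{q_p}$ and multiply each $x_e$ by the monomial $t_1^{i_1}\cdots t_p^{i_p}$, where $\ell(e)=(i_1,\dots,i_p)$. Then interpolate $P$ in $t_1,\dots,t_p$ and add the coefficients whose exponent is congruent to $\gamma$.

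It remains to prove $w$-dependence. We may assume $P\ne0$. Summing over the $s$ complex characters of $\Gamma$ gives
\[
g=\frac1s\sum_\chi\overline{\chi(\gamma)}\,P_\chi,\qquad P_\chi(x):=P\big((\chi(\ell(e))x_e)_e\big).
\]
Fix $W$ and $\chi$, and let $A_\chi(x)$ be the matrix whose Pfaffian is $P_\chi(x)$. Let $C$ have the $2w$ columns $\chi(\ell(e))u_e$ and $v_e$ for $e\in W$. For a vector $y$ supported on $W$, we have $A_\chi(x+y)=A_\chi(x)+CB(y)C^\top$, where $B(y)$ is block diagonal with blocks $\left(\begin{smallmatrix}0&y_e\\-y_e&0\end{smallmatrix}\right)$. Hence
\[
\left(\frac{P_\chi(x+y)}{P_\chi(x)}\right)^{2}=\det\big(I+B(y)K_\chi\big),\qquad K_\chi:=C^\top A_\chi(x)^{-1}C .
\]
Take the square root with constant term $1$, as a power series in $y$. Its coefficients are polynomials in the entries of $K_\chi$, and its coefficient of $y^U$ is $\partial_UP_\chi/P_\chi$.

The skew-symmetric matrix $K_\chi$ has $w(2w-1)$ entries above the diagonal. So all $\partial_Ug$ with $U\subseteq W$ lie in a field generated over $\mathbb C$ by $s(1+w(2w-1))\le2sw^2<2^w$ elements. They are therefore algebraically dependent over $\mathbb C$. The coefficients of a relation of given degree solve a rational linear system, so there is also a relation over $\qq$.
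\end{proof}

\section{A polynomial algorithm for the cheapest monomial}\label{sec:alg}

Throughout this section, $w$ is fixed and $g$ is a nonzero $w$-dependent polynomial with integer coefficients of absolute value at most $2^H$. We may assume $m\ge\max\{w,2\}$. For $c\in\zz^m$, let $\mu(c)$ be the minimum of $c(S)$ over the support of $g$.

\paragraph{Some challenges.}
The value $\mu(c)$ is the lowest exponent of $\eps$ in $g(\eps^{c_1}x_1,\dots,\eps^{c_m}x_m)$. The exponents are exponentially large, so we cannot interpolate. Nor does it suffice to compute the leading terms of the $s$ Pfaffians in Theorem~\ref{t:poly}. These terms come from the unconstrained optimum, and they cancel over the entire gap between the unconstrained and the constrained optimum.

\subsection{The algorithm}

We keep track of all near-optimal solutions at once. Define
\[
G_c(x,\eps)=\sum_Sg_S\,\eps^{c(S)-\mu(c)}x^S,\qquad
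N_c(x,\eps)=\sum_{S\colon c(S)<\mu(c)+m}g_S\,\eps^{c(S)-\mu(c)}x^S .
\]
Thus $N_c$ has degree less than $m$ in $\eps$, and $N_c\equiv G_c\pmod{\eps^m}$. An \emph{evaluator} for $N_c$ is a procedure that maps $x\in\zz^m$ to $N_c(x,\eps)\in\zz[\eps]$.

\paragraph{Sketch of our algorithm.}
As in classical cost scaling \cite{Gabow}, we read the costs one bit at a time. An evaluator for the current costs gives an evaluator for the next ones. However, each new evaluation calls the old evaluator $m+1$ times, so this alone takes exponential time.

After every bit, we therefore replace the evaluator by a table of polynomial size. The table holds the derivatives of order less than $w$ at one random point, together with rules that express each derivative of order $w$ through lower ones. The key fact is that such rules exist for the \emph{truncated} polynomial $N_c$ and lose no precision.

That low-order data can determine a whole polynomial is familiar from the reconstruction of matrices from principal minors \cite{RKT}. Our use of Jacobians is in the spirit of \cite{BMS}.

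All random numbers are drawn uniformly from $\{1,\dots,Q\}$, with $Q$ fixed later. We use the Schwartz--Zippel lemma: a nonzero polynomial of degree at most $d$ vanishes at a random point with probability at most $d/Q$.

\paragraph{The scaling step.}

\begin{lem}\label{l:scale}
Let $c'=2c+b$ with $b\in\{0,1\}^m$. Given $\mu(c)$ and an evaluator for $N_c$, we can obtain $\mu(c')$ and an evaluator for $N_{c'}$, with error probability at most $m/Q$. Each evaluation of $N_{c'}$ uses $m+1$ evaluations of $N_c$.
\end{lem}

\begin{proof}
Put $\delta=\mu(c')-2\mu(c)$, so that $0\le\delta\le m$. Consider
\[
M(x,\eps):=N_c\big((\eps^{b_e}x_e)_e,\eps^2\big)=\sum_{S\colon c(S)<\mu(c)+m}g_S\,\eps^{c'(S)-2\mu(c)}x^S .
\]
A set omitted from this sum has $c'(S)\ge2\mu(c)+2m\ge\mu(c')+m$. Hence $\delta$ is the lowest exponent of $\eps$ in $M$, and $N_{c'}$ is $\eps^{-\delta}M$ truncated modulo $\eps^m$.

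The polynomial $N_c((t^{b_e}x_e)_e,\eps)$ has degree at most $m$ in $t$. Interpolating it from $t=0,\dots,m$ gives $M(x,\eps)$. One evaluation at a random $x$ reveals $\delta$, unless the coefficient of $\eps^\delta$ vanishes at $x$.
\end{proof}

\paragraph{A relation between gradients.}
Now fix $c$ and write $G=G_c$ and $N=N_c$. Gradients are taken with respect to $x$. The next lemma turns an arbitrary dependence into one whose top coefficient is not divisible by $\eps$.

\begin{lem}\label{l:grad}
For every $W\subseteq[m]$ with $|W|=w$, there are polynomials $q,q_U\in\qq[x,\eps]$ such that $\eps\nmid q$ and
\begin{equation}\label{e:grad}
q\,\nabla\partial_WN\equiv\sum_{U\subsetneq W}q_U\,\nabla\partial_UN\pmod{\eps^m}.
\end{equation}
\end{lem}

\begin{proof}
Take an algebraic relation of minimum degree among the $\partial_Ug$ and differentiate it. This gives $\sum_{U\subseteq W}\kappa_U\nabla\partial_Ug=0$ with polynomials $\kappa_U(x)$. By minimality of the degree, they are not all zero.

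We have $\partial_e\partial_UG=\eps^{c_e+c(U)-\mu(c)}(\partial_e\partial_Ug)(\eps^cx)$, where $\eps^cx=(\eps^{c_e}x_e)_e$. Hence
\begin{equation}\label{e:dep}
\sum_{U\subseteq W}\lambda_U\nabla\partial_UG=0\qquad\text{for}\qquad\lambda_U=\eps^{j-c(U)}\kappa_U(\eps^cx).
\end{equation}
We choose the integer $j$ so that all $\lambda_U$ are polynomials and not all of them are divisible by $\eps$.

Let $T$ be inclusion-wise maximal with $\eps\nmid\lambda_T$. Apply $\partial_{W\setminus T}$ to \eqref{e:dep} and expand by the product rule. As $G$ is multilinear, $\partial_J\partial_UG$ equals $\partial_{J\cup U}G$ if $J\cap U=\emptyset$, and is zero otherwise. So we obtain another relation of the form \eqref{e:dep}.

In this relation, $\nabla\partial_WG$ arises exactly from the pairs with $J=W\setminus U\subseteq W\setminus T$. Its coefficient is
\[
q=\sum_{T\subseteq U\subseteq W}\partial_{U\setminus T}\lambda_U\equiv\lambda_T\not\equiv0\pmod\eps ,
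\]
where we used the maximality of $T$. Moving the other terms to the right and reducing modulo $\eps^m$ gives \eqref{e:grad}.
\end{proof}

The polynomials $q$ and $q_U$ may have exponential degree in $\eps$. The algorithm never computes them.

\paragraph{Local rules.}
For an expression in $\tau$ and $\eps$, let $[\,\cdot\,]$ delete all terms $\tau^j\eps^i$ with $j>m$ or $i\ge m$.

\begin{defi}
Let $a\in\zz^m$ and $|W|=w$. A \emph{rule for $W$ at $a$} is a polynomial $\Phi$ in variables $Z_U$, $U\subsetneq W$, with the following properties. It has total degree at most $m$. Its coefficients are rational combinations of the powers $\eps^i$ with $-2^{w+1}m^2\le i<m$. Finally, for all $v\in\qq^m$,
\begin{equation}\label{e:rule}
\partial_WN(a+\tau v)=\Big[\Phi\Big(\big(\partial_UN(a+\tau v)-\partial_UN(a)\big)_{U\subsetneq W}\Big)\Big].
\end{equation}
\end{defi}

\begin{lem}\label{l:rule}
For every $W$ with $|W|=w$, there is a nonzero polynomial $\Delta_W\in\qq[x]$ of degree at most $2^wm$ such that a rule for $W$ exists at every $a$ with $\Delta_W(a)\ne0$.
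\end{lem}

\begin{proof}
Write $h=\partial_WN$, and list the polynomials $\partial_UN$, $U\subsetneq W$, as $f_1,f_2,\dots$. Let $p<2^w$ be the rank of their gradients over $\qq(x,\eps)$. Order the list so that $\nabla f_1,\dots,\nabla f_p$ are independent.

Among the nonzero $p\times p$ minors of these $p$ gradients, choose a minor $D$ whose lowest exponent $\sigma$ of $\eps$ is smallest. (For $p=0$, take $D=1$.) Renumber the variables so that $D$ uses the columns $1,\dots,p$. Let $\Delta_W$ be the coefficient of $\eps^\sigma$ in $D$. Then $\sigma\le2^wm$ and $\deg\Delta_W\le2^wm$.

Suppose $\Delta_W(a)\ne0$. Substitute $x=a+y$ and work in the power series ring $R=\qq[[y,\eps]]$. There, $D$ equals $\eps^\sigma$ times a unit.

\emph{Step 1: $h$ is constant modulo $\eps^m$ along the fibers of $f$.}
For $j>p$, there is a unique derivation
\[
\theta_j=\partial_j+\sum_{i\le p}\eta_{ij}\,\partial_i
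\]
that annihilates $f_1,\dots,f_p$. By Cramer's rule, each $\eta_{ij}$ is, up to sign, a $p\times p$ minor divided by $D$. By the choice of $D$, we have $\eta_{ij}\in R$, so $\theta_j$ maps $R$ to $R$.

The other gradients $\nabla f_i$ are combinations of the first $p$, so $\theta_j$ annihilates every $f_i$. Thus \eqref{e:grad} gives $q\,\theta_jh\in\eps^mR$. Since $\eps$ is prime in $R$ and does not divide $q$, we conclude that
\begin{equation}\label{e:small}
\theta_jh\in\eps^mR\qquad\text{for all }j>p.
\end{equation}

\emph{Step 2: integration.}
Let $\mathbb K=\qq((\eps))$, let $z_i=f_i(a+y)-f_i(a)$ for $i\le p$, and let $y'=(y_{p+1},\dots,y_m)$. Since $D(a)\ne0$ in $\mathbb K$, the tuple $(z,y')$ is a system of formal coordinates of $\mathbb K[[y]]$. In these coordinates, $\theta_j$ is the partial derivative with respect to $y_j$.

Express $h$ in these coordinates and set $y'=0$. The result is a series $\Phi_0(z)\in\mathbb K[[z]]$. By Taylor's formula,
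\[
\Phi_0(z)=\sum_{\nu}\frac{(-y')^\nu}{\nu!}\,\theta^\nu h ,
\]
where $\nu$ runs over all multi-indices. The term with $\nu=0$ is $h$. All other terms lie in $\eps^mR$, by \eqref{e:small} and because each $\theta_j$ is $\qq[[\eps]]$-linear and preserves $R$. Hence
\begin{equation}\label{e:phi}
\Phi_0(z)-h(a+y)\in\eps^mR .
\end{equation}

\emph{Step 3: the denominators of $\Phi_0$.}
On $y'=0$, write $z=Lu+F(u)$, where $u=(y_1,\dots,y_p)$, the matrix $L$ is over $\qq[\eps]$, and $F$ collects the terms of degree at least two. Since $\det L=D(a)$, the matrix $L'=\eps^\sigma L^{-1}$ has entries in $\qq[[\eps]]$.

Substituting $u=\eps^\sigma\tilde u$ and $z=\eps^{2\sigma}\tilde z$ gives
\[
\tilde u+L'\,\eps^{-2\sigma}F(\eps^\sigma\tilde u)=L'\tilde z .
\]
All coefficients here lie in $\qq[[\eps]]$, and the linear part on the left is the identity. So $\tilde u$ is a power series in $\tilde z$ over $\qq[[\eps]]$. The same then holds for $\Phi_0=h(a+(\eps^\sigma\tilde u,0))$. Consequently, the coefficients of degree $d$ of $\Phi_0(z)$ contain no power of $\eps$ below $\eps^{-2\sigma d}$.

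Let $\Phi$ arise from $\Phi_0$ by deleting the terms of degree greater than $m$ in $z$, and the terms with an exponent of $\eps$ at least $m$. By Step 3, $\Phi$ has the required form. Put $y=\tau v$. Each $z_i$ becomes a polynomial in $\tau$ and $\eps$ that is divisible by $\tau$, so the deleted terms vanish under $[\,\cdot\,]$. Also, $h(a+\tau v)$ is unchanged by $[\,\cdot\,]$. Now \eqref{e:phi} gives \eqref{e:rule}.
\end{proof}

\paragraph{Compression.}
A \emph{table} for $N$ consists of a point $a$, the values $\partial_UN(a)$ for all $|U|<w$, and a rule at $a$ for every $W$ with $|W|=w$.

\begin{lem}\label{l:eval}
From a table, $N(x,\eps)$ can be computed exactly, in time polynomial in $H$ and in the sizes of the table and of $x$.
\end{lem}

\begin{proof}
Let $v=x-a$ and $v^i=(v_1,\dots,v_i,0,\dots,0)$. For $i=0,\dots,m$, we compute the polynomials
\[
J^i_U=\partial_UN(a+\tau v^i)\in\zz[\tau,\eps],\qquad|U|<w .
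\]
The table contains all $J^0_U$. By multilinearity, $J^i_U=J^{i-1}_U$ if $i\in U$. Otherwise,
\[
J^i_U=J^{i-1}_U+\tau v_i\;\partial_{U\cup\{i\}}N(a+\tau v^{i-1}).
\]
If $|U|+1<w$, the last derivative is already known. If $|U|+1=w$, we get it from the rule for $W=U\cup\{i\}$, applied to the differences $J^{i-1}_{U'}-J^0_{U'}$ for $U'\subsetneq W$. In the end, $N(x,\eps)$ is $J^m_\emptyset$ at $\tau=1$.

Every $J^i_U$ is an exact value of a derivative of $N$, whose coefficients are bounded by $2^H$. So the numbers keep polynomial size from step to step.
\end{proof}

\begin{lem}\label{l:learn}
Given an evaluator for $N$, a table can be computed with $m^{O(2^w)}$ evaluations at points with entries of size $O(\log(mQ))$. The error probability is at most $m^{O(2^w)}/Q$. The remaining time and the size of the table are at most $m^{O(2^w)}(H+\log Q)^{O(1)}$.
\end{lem}

\begin{proof}
Choose $a$ at random. By Lemma~\ref{l:rule}, rules exist for all $W$, except with probability at most $\binom mw2^wm/Q$. A value of $\partial_UN$ is a signed sum of $2^{|U|}$ values of $N$, obtained by setting the variables in $U$ to $0$ or $1$. By interpolation, we can thus compute $\partial_UN(a+\tau v)$ for every $|U|\le w$ and every integer vector $v$.

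Fix $W$. A rule is described by $n_0=m^{O(2^w)}$ rational unknowns. For a given $v$, comparing coefficients in \eqref{e:rule} gives linear equations in these unknowns. The coefficients of the equations are polynomials in $v$ of degree at most $m$. Make the equations homogeneous by multiplying the left side of \eqref{e:rule} by one more unknown, and let $\mathcal L$ be the space of vectors that satisfy them for all $v$.

Draw $n_0+1$ random vectors $v$, one after the other. Suppose that the solution space of the equations collected so far is larger than $\mathcal L$, and fix a solution outside $\mathcal L$. Some equation evaluates at this solution to a nonzero polynomial in $v$. So the next sample lowers the dimension, except with probability at most $m/Q$.

Hence the sampled equations define $\mathcal L$, except with probability at most $(n_0+1)m/Q$. Gaussian elimination then finds a vector in $\mathcal L$ whose extra coordinate is $1$, and this vector is a rule. The entries of the linear system are computed from values of $N$ at small points. Their size depends neither on $c$ nor on the evaluator that supplied them.
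\end{proof}

\paragraph{The scaling algorithm.}
We use the following theorem of Frank and Tardos \cite{FT}. Given $c\in\qq^m$, one can compute in strongly polynomial time an integer vector $\bar c$ with entries of $O(m^3)$ bits such that $c^\top z$ and $\bar c^\top z$ have the same sign for all $z\in\{-1,0,1\}^m$.

\medskip\noindent
Input: an evaluation oracle for a $w$-dependent polynomial $g$, the bound $H$, and $c\in\qq^m$\\
Output: a cheapest set in the support of $g$
\begin{enumerate}
\item Evaluate $g$ at a random point. If the value is zero, report that the support is empty.
\item Replace $c$ by $\bar c$, and then each $c_e$ by $2^mc_e+2^{e-1}$. Choose $n=O(m^3)$ with $2^n>\|c\|_\infty$, and put $c^j=\lfloor c/2^{n-j}\rfloor$ for $j=0,\dots,n$.
\item We have $-c^0\in\{0,1\}^m$. Obtain $\mu(c^0)$ and an evaluator for $N_{c^0}$ by interpolating $g(t^{-c^0}x)$ in $t$ and setting $t=1/\eps$, using one random $x$ to find $\mu(c^0)$.
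\item For $j=0,\dots,n-1$:
\begin{itemize}
\item Compute a table for $N_{c^j}$ by Lemma~\ref{l:learn}, and discard the previous evaluator.
\item Using this table and Lemma~\ref{l:eval}, obtain $\mu(c^{j+1})$ and an evaluator for $N_{c^{j+1}}$ by Lemma~\ref{l:scale}.
\end{itemize}
\item Return the set $S$ with $\sum_{e\in S}2^{e-1}\equiv\mu(c^n)\pmod{2^m}$.
\end{enumerate}

\begin{theorem}\label{t:main}
Fix $w$. Given an evaluation oracle for a $w$-dependent polynomial with integer coefficients of absolute value at most $2^H$, and costs $c\in\qq^m$, the algorithm finds a cheapest set in the support, or reports that the support is empty, with probability at least $2/3$. After a strongly polynomial rounding of the costs, it needs $m^{O(2^w)}(H+1)^{O(1)}$ time and oracle calls.
\end{theorem}

\begin{proof}
Rounding preserves the order of all sets. Since $\sum_e2^{e-1}<2^m$, the perturbation only breaks ties, and the optimal value modulo $2^m$ encodes the optimal set. We have $c^{j+1}-2c^j\in\{0,1\}^m$, so Lemma~\ref{l:scale} applies in every round.

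There are $O(m^3)$ rounds, each failing with probability at most $m^{O(2^w)}/Q$. So some $Q=m^{O(2^w)}$ bounds the total error probability by $1/3$. Each round uses only the table of the preceding round, or the oracle for $g$ in the first round. The size bound of Lemma~\ref{l:learn} is the same in all rounds, and the time bound follows. A run that exceeds this bound has failed and is stopped.
\end{proof}

Combining Theorems~\ref{t:parity}, \ref{t:poly} and \ref{t:main}, we obtain the result announced in the introduction.

\begin{cor}\label{c:main}
For every fixed finite abelian group $\Gamma$, problems $(Q^\Gamma)$ and $(P^\Gamma_{=k})$ can be solved in randomized polynomial time. The number of arithmetic operations does not depend on the costs.
\end{cor}

\section{Recovery in batches -- an application}\label{sec:rec}

In the recoverable robust matroid basis problem with interval uncertainty \cite{LPT}, a basis $X$ is bought at costs $c_1$. Then second-stage costs $c'(e)\in[\underline c(e),\overline c(e)]$ are revealed, and $X$ is changed into a basis $Y$ with $|Y\setminus X|\le k$ at cost $c'(Y)$. The aim is to minimize the total cost in the worst case.

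We add two features. Installing a new element $e$ costs an extra amount $\rho(e)$. Moreover, new elements of a class $R_i\subseteq E$ come in batches of size $q_i$, so $|(Y\setminus X)\cap R_i|$ must be a multiple of $q_i$ for $i=1,\dots,p$.

\begin{cor}
For fixed $p$ and $q_1,\dots,q_p$, this problem can be solved in randomized polynomial time for every rationally represented matroid.
\end{cor}

\begin{proof}
The feasible recoveries do not depend on the scenario, so $c'=\overline c$ is a worst case for every $X$. We have $\rho(Y\setminus X)=\rho(Y)-\rho(X\cap Y)$, and the counts $|(Y\setminus X)\cap R_i|$ split in the same way. For each value of $|X\cap Y|$, we thus get an instance of $(P^\Gamma_{=k})$ with $\Gamma=\zz_{q_1}\times\dots\times\zz_{q_p}$. Solve these instances for all admissible values and return the best solution.
\end{proof}

\section{Matchings, $T$-joins and circulations}\label{sec:graphs}

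In this section, edges and arcs have arbitrary rational costs and labels in a fixed group $\Gamma$. The input has no matrices, so the algorithms are strongly polynomial. A \emph{$T$-join} is an edge set whose vertices of odd degree are exactly those in $T$. Weights are \emph{conservative} if no cycle has negative weight.

\begin{theorem}
Each of the following can be found in randomized strongly polynomial time:
\begin{enumerate}
\item[(i)] a cheapest perfect matching with label $\gamma$ in an arbitrary graph;
\item[(ii)] a cheapest $T$-join with label $\gamma$;
\item[(iii)] a shortest odd cycle in an undirected graph with conservative weights;
\item[(iv)] a cheapest integer circulation $\varphi$ with $\sum_a\varphi(a)\ell(a)=\gamma$, for finite integer lower and upper bounds given in binary.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Represent each edge by the unit vectors of its two ends. The parity bases are then the perfect matchings, and Corollary~\ref{c:main} applies.

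(ii) Replace each edge $e=uv$ by two vertices $(e,u)$ and $(e,v)$, joined by an edge with the cost and label of $e$. For each vertex $v$, form a clique of cost and label zero on the vertices $(e,v)$. Add one more vertex to this clique if $\deg(v)+|T\cap\{v\}|$ is odd. A set of original edges extends to a perfect matching by clique edges exactly when it leaves an even number of vertices in each clique. This holds exactly when it is a $T$-join. Now apply (i).

(iii) By (ii), find a cheapest $\emptyset$-join with an odd number of edges. It splits into cycles of nonnegative weight, and one of them is odd. That cycle weighs no more than the join. Since every odd cycle is itself an odd $\emptyset$-join, it is a shortest one.

(iv) We use the usual proximity argument, as in \cite{NSZ}. Compute a cheapest integer circulation $\varphi^0$, ignoring the labels. Let $\varphi^*$ be an optimal labeled circulation that is closest to $\varphi^0$ in the $1$-norm. Decompose $\varphi^*-\varphi^0$ conformally into unit cycle flows. Each has nonnegative cost, by the optimality of $\varphi^0$.

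If there were $s$ or more cycles, two partial sums of their labels would agree. Removing the cycles in between would give an optimal solution closer to $\varphi^0$. Hence $\|\varphi^*-\varphi^0\|_\infty<s$.

It therefore suffices to find a cheapest Eulerian arc set of the appropriate label in the residual network, with fewer than $s$ unit copies of each residual arc. Backward copies carry the negated cost and label. For each such arc $a$, create vertices $a^+$ and $a^-$, joined by an edge of cost and label zero. Also join $a^+$ to $b^-$, with the cost and label of $a$, whenever the head of $a$ is the tail of $b$. The arcs whose zero edge is unused in a perfect matching form an Eulerian set, and every Eulerian set arises in this way. Now apply (i).
\end{proof}

\end{document}
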